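\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\F{\mathbb F}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf 1}
\newcommand\bA{\mathbf A}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\av}[1]{\left\langle #1 \right\rangle}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\pa}[1]{\left( #1 \right)}
\newcommand{\qtx}[1]{\quad\text{#1}\quad}

\begin{document}

\title[Ground state lifting and equiangular lines]
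{Ground state lifting on expanders and polynomial growth for equiangular lines with a fixed angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the maximal number $N_\alpha(d)$ of equiangular lines in $\R^d$ with common angle $\arccos\alpha$, for fixed $\alpha$ and large $d$. The excess $N_\alpha(d)-d$ is known to be bounded unless $\lambda=(1-\alpha)/(2\alpha)$ is a totally real algebraic integer that is the largest of its conjugates. Let $\lambda$ be a sufficiently large integer multiple of any positive number of this kind. We show that the excess grows linearly if no conjugate of $\lambda$ lies below $-\lambda$, and that otherwise it lies between $d^{1/2-\eps}$ and $d^{1-\tau}$ for some $\tau>0$. The previous lower bound in the sublinear case was of order $\log\log d$. Our lower bound comes from lifting the ground state energies of a family of discrete Schr\"odinger operators, indexed by the words of an algebraic-geometric code.
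\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We consider families of lines through the origin of $\R^d$ in which any two lines meet at the angle $\arccos\alpha$, where $\alpha\in(0,1)$ is fixed. Let $N_\alpha(d)$ denote the largest size of such a family. Throughout the paper $\alpha$ and $\lambda>0$ are related by
\begin{equation}
\lambda=\frac{1-\alpha}{2\alpha},\qtx{that is,}\alpha=\frac1{2\lambda+1}.
\end{equation}
One always has $N_\alpha(d)\ge d$. Our subject is the \emph{excess} $N_\alpha(d)-d$ as $d\to\infty$.

We show that the excess can grow like a power of $d$ without being linear. Along the integer multiples $\lambda$ of any positive algebraic integer, the conjugates of $\lambda$ eventually decide whether it is bounded, of power growth, or linear. The main tool is the lifting of the ground state energy by a potential with dense support; a similar effect on $\Z^d$ was shown by Elgart and Klein \cite{EK}.

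\subsection{The growth of the excess}
The study of $N_\alpha(d)$ for fixed $\alpha$ goes back to Lemmens and Seidel \cite{LS}. Let $k(\lambda)$ be the least number of vertices of a graph whose adjacency matrix has spectral radius $\lambda$, with $k(\lambda)=\infty$ if there is no such graph. Building on \cite{BDKS,JP}, Jiang, Tidor, Yao, Zhang and Zhao \cite[Theorem~1.2]{JTYZZ} proved that
\begin{equation}\label{eq:exact}
N_\alpha(d)=\left\lfloor\frac{k(d-1)}{k-1}\right\rfloor\qtx{for all large $d$, if}k=k(\lambda)<\infty .
\end{equation}
If $k(\lambda)=\infty$, they showed that the excess is $O(d/\log\log d)$.

\begin{definition}
A positive real number is \emph{admissible} if it is a totally real algebraic integer and is the largest of its conjugates.
\end{definition}

Jiang and Polyanskii \cite[Propositions~15 and~23]{JP} showed that
\begin{equation}\label{eq:JP}
d\le N_\alpha(d)\le d+2\qtx{if $\lambda$ is not admissible.}
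\end{equation}
This leaves the admissible $\lambda$ with $k(\lambda)=\infty$. By the Perron--Frobenius Theorem, these include all admissible $\lambda$ with a conjugate below $-\lambda$. Determining the growth of the excess in this remaining case is posed as an open problem in \cite{JTYZZ}, in the remark after Theorem~1.2. The excess was conjectured to be bounded \cite{JP}, \cite[Conjecture~6.1]{JTYZZ}. Schildkraut \cite{Sch} disproved this by finding infinitely many such $\lambda$ with an excess of order at least $\log\log d$. We know of no larger lower bound in the literature for any $\lambda$ with $k(\lambda)=\infty$.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\theta$ be admissible and let $\eps\in(0,\frac12)$. There exists $t_0=t_0(\theta,\eps)$ such that the following holds for $\lambda=t\theta$ and every integer $t\ge t_0$.
\begin{enumerate}[{\rm(i)}]
\item If no conjugate of $\theta$ lies below $-\theta$, then $k(\lambda)<\infty$, so the excess grows linearly and is given by \eqref{eq:exact}.
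\item If some conjugate of $\theta$ lies below $-\theta$, then there exists $\tau>0$ such that
\begin{equation}\label{eq:main}
d+d^{\frac12-\eps}\le N_\alpha(d)\le d+d^{1-\tau}\qtx{for all large}d .
\end{equation}
\end{enumerate}
\end{theorem}

For example, \eqref{eq:main} holds for $\alpha=(t\sqrt5-t+1)^{-1}$ and all large $t$, as we see by taking $\theta=(\sqrt5-1)/2$. If a positive algebraic integer $\theta$ is not admissible, then \eqref{eq:JP} applies to all its multiples. Thus \eqref{eq:JP} and Theorem~\ref{thm:main} together cover the large multiples of every positive algebraic integer.

The upper bound in \eqref{eq:main} does not require $\lambda$ to be a large multiple.

\begin{theorem}\label{thm:upper}
If $\lambda$ is an algebraic integer with a real conjugate $-\mu<-\lambda$, then $N_\alpha(d)=d+O(d^{1-\tau})$ for some $\tau=\tau(\alpha)>0$.
\end{theorem}

The lower bound in \eqref{eq:main} is proved in Section~\ref{sec:lower}, Theorem~\ref{thm:upper} in Section~\ref{sec:upper}, and Theorem~\ref{thm:main}(i) in Section~\ref{sec:linear}.

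\begin{remark}
In case {\rm(ii)} we determine $\log(N_\alpha(d)-d)$ up to a constant factor. We do not determine the exponent, and Theorem~\ref{thm:main} says nothing about small multiples of $\theta$. The behavior there may be different. Djaljapayan, Liao and Yu \cite{DLY} also exploit a conjugate $-\mu<-\lambda$. They obtain the inequality $m(\mu^2-\lambda\rho)\le\rho(\rho-\lambda)$ for the multiplicity $m$ of $\lambda$ as the second eigenvalue of a graph with spectral radius $\rho$. This bounds $m$ when $\mu^2>\lambda\rho$.
\end{remark}

\subsection{Fixed second eigenvalues and ground state energies}
The excess is governed by the multiplicity of the \emph{fixed} number $\lambda$ as the second largest adjacency eigenvalue of connected graphs of bounded degree. The size of this multiplicity is the subject of \cite[Question~6.4]{JTYZZ}. The graphs of \cite{Sch} have $N$ vertices and multiplicity of order $\log\log N$. Haiman, Schildkraut, Zhang and Zhao \cite{HSZZ} reach multiplicity $\sqrt{N/\log_2N}$, but their second eigenvalue is not prescribed, so their graphs give no bound on $N_\alpha(d)$ for a fixed $\alpha$.

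\begin{theorem}\label{thm:graphs}
Let $\theta$ be admissible and let $\eps\in(0,\frac12)$. For every sufficiently large integer $t$ there are connected graphs of uniformly bounded degree, with arbitrarily large numbers $N$ of vertices, whose second largest eigenvalue is $t\theta$ and has multiplicity at least $N^{\frac12-\eps}$.
\end{theorem}

Theorem~\ref{thm:graphs} is proved in Section~\ref{sec:graphs}. Both lower bounds are derived from the next theorem, in which no algebraic number appears. We write $\one$ for the constant function $1$ and $J$ for the matrix with all entries equal to $1$. Inequalities between symmetric matrices are meant in the sense of quadratic forms, unless they are said to be entrywise.

\begin{theorem}\label{thm:signed}
Given $\eps,\delta\in(0,\frac12)$, there exist positive integers $c$ and $D$ with the following property. For every sufficiently large $n_0$ there are $n\le n_0$ and symmetric $n\times n$ integer matrices $B$ and $U$ such that:
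\begin{enumerate}[{\rm(i)}]
\item $\abs{B_{xy}}\le U_{xy}$ for all $x,y$, and $U\one=D\one$.
\item $0\le U\le\delta c$ on $\one^\perp$.
\item $0\le B\le c$, and $c$ is an eigenvalue of $B$ of multiplicity at least $n_0^{\frac12-\eps}$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:signed} is proved in Section~\ref{sec:ground}. In \cite{EK}, a potential supported on a relatively dense subset of $\Z^d$ is shown to raise the ground state energy by a definite amount, uniformly in the volume. A similar lifting occurs here for exponentially many operators at once.

The Fourier transform splits the operators from which $B$ and $U$ are built into Schr\"odinger operators on one expander graph. There is one such operator for each word of a linear code, and its potential is determined by the support of the word. The minimum distance of the code makes every nonzero support dense, so all these ground state energies are lifted.

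We need to know the smallest lifting exactly. To this end we add a small quadratic term to the potential, which outweighs the second order term in a Schur complement estimate (Lemma~\ref{lem:lift}). The smallest lifting is then attained by the words whose zeros are spread evenly. For these words the ground state is constant, and its energy does not depend on the size of the graph.

Several ingredients have known sources.
\begin{itemize}
\item Codes with exponentially many words in a ball of radius below the minimum distance were constructed by Dumer, Micciancio and Sudan \cite{DMS}.
\item Our count of such words by divisor classes is close to that of Ashikhmin, Barg and Vl\u adu\c t \cite{ABV}.
\item Coupling an abelian Cayley graph to an expander on its generators is the replacement product of \cite{RVW,ALW}.
\item We pass from signed matrices to graphs by $2$-lifts \cite{BL}. Lifts were used for the present problem in \cite{Sch}.
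\end{itemize}

\section{Ground state energies attached to a code}\label{sec:ground}

In this section we prove Theorem~\ref{thm:signed}.

\subsection{Lifting the ground state energy on an expander}
For a function $V$ on $\set{1,\dots,M}$ we write $\av V=\frac1M\sum_iV_i$, and we also denote by $V$ the operator of multiplication by $V$. The following lemma resembles the lifting estimates of \cite{EK}. It uses a spectral gap, and in return it is exact for constant potentials.

\begin{lemma}\label{lem:lift}
Let $L$ be a real symmetric $M\times M$ matrix with $L\one=0$ and $L\ge\gamma>0$ on $\one^\perp$. Let $V$ be a real potential such that
\begin{equation}\label{eq:lift}
\norm V_\infty\le\frac\gamma2\qtx{and}\av V\ge\frac2\gamma\av{V^2}.
\end{equation}
Then $L+V\ge0$.
\end{lemma}

\begin{proof}
Write a real function as $\psi=a\one+\varphi$ with $\av\varphi=0$. Then
\begin{equation}
\av{\psi\,(L+V)\psi}\ge a^2\av V+2a\av{V\varphi}+\tfrac\gamma2\av{\varphi^2}\ge a^2\pa{\av V-\tfrac2\gamma\av{V^2}}\ge0 .
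\end{equation}
Here we used $2\abs{aV\varphi}\le\frac2\gamma a^2V^2+\frac\gamma2\varphi^2$.
\end{proof}

We will use the following consequence of Friedman's theorem \cite{F,Bo}.

\begin{lemma}\label{lem:friedman}
For every integer $a\ge0$ and every sufficiently large even $R$, there is a simple $a$-regular graph on $R$ vertices whose adjacency matrix $Z_a$ has norm at most $2\sqrt a$ on $\one^\perp$.
\end{lemma}

For $a\le4$ any $a$-regular graph will do. For larger $a$, the cited theorem says that for a uniformly random $a$-regular graph this norm is at most $2\sqrt{a-1}+o(1)$, with probability tending to one as $R\to\infty$.

\subsection{Codes with many evenly spread words}
We recall two facts about curves over finite fields. Let $p$ be a prime.
\begin{enumerate}[(a)]
\item For every prime $\ell\ge5$ with $\ell\ne p$, the modular curve $X_0(\ell)$ over $\F_{p^2}$ is smooth, projective and geometrically connected. It has genus at most $\frac{\ell+1}{12}$, and at least $\frac{(p-1)(\ell+1)}{12}$ rational points \cite{Ih,TVZ}.
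\item Such a curve of genus $g$ over $\F_{p^2}$ has at most $(p+1)^{2g}$ divisor classes of any given degree. This follows from Weil's theorem; see \cite[Chapter~5]{St}.
\end{enumerate}

\begin{lemma}\label{lem:code}
Let $\eta\in(0,\frac16)$. There exist a prime $p$ and an integer $b\ge2$ such that for every sufficiently large $M$ we can find a vector space $C'$ over $\F_{p^2}$ of dimension at most $M+1$, a hyperplane $C\subset C'$, and linear forms $\xi_{ij}$ on $C'$, where $1\le i\le M$ and $1\le j\le b$, with the following properties. Setting
\begin{equation}
y_i(f)=\abs{\set{j:\ \xi_{ij}(f)=0}}\qtx{for}f\in C',
\end{equation}
we have:
\begin{enumerate}[{\rm(i)}]
\item $\av{y(f)}\le1$ for all $f\in C'\setminus\set0$.
\item $\av{y(f)}\le1-\eta$ for all $f\in C\setminus\set0$.
\item At least $p^{(1-5\eta)M-2}$ elements $f\in C'\setminus C$ satisfy $y_i(f)=1$ for all $i$.
\end{enumerate}
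\end{lemma}

\begin{proof}
Take $p$ so large that $b=\lfloor\eta(p-1)/3\rfloor$ satisfies
\begin{equation}\label{eq:b}
b\ge2\qtx{and}b\ge p^{1-5\eta}(p+1)^{4\eta}.
\end{equation}
For large $M$ choose a prime $\ell>\max\set{p,3}$ with $6\eta M\le\ell+1\le12\eta M$. The curve $X_0(\ell)$ has genus $g\le\eta M$ and at least $\eta(p-1)M/2\ge bM+1$ rational points. Fix distinct rational points $P_0$ and $P_{ij}$, where $1\le i\le M$ and $1\le j\le b$.

There are $b^M$ divisors of the form $\sum_{i=1}^MP_{i,j(i)}$, all of degree $M$. By (b), at least $b^M(p+1)^{-2g}$ of them are zero divisors of sections of one line bundle $\mathcal L$ of degree $M$. Choose one section for each of these divisors, and call the chosen sections \emph{even}. The space $H^0(\mathcal L)$ of all sections has dimension at most $M+1$.

Let $e=\lceil\eta M\rceil$, and let $C\subset H^0(\mathcal L)$ consist of the sections vanishing to order at least $e$ at $P_0$. Its codimension is at most $e$. Hence some coset $f_0+C$ contains at least
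\begin{equation}
b^M(p+1)^{-2g}p^{-2e}\ge\pa{b\,(p+1)^{-4\eta}}^Mp^{-2}\ge p^{(1-5\eta)M-2}
\end{equation}
even sections, where we used \eqref{eq:b}. Even sections do not vanish at $P_0$, so $f_0\notin C$.

Set $C'=C\oplus\F_{p^2}f_0$. Let $\xi_{ij}$ be evaluation at $P_{ij}$, after identifying the fiber of $\mathcal L$ at that point with $\F_{p^2}$. The even sections in $f_0+C$ give (iii). A nonzero section has $M$ zeros counted with multiplicity, which gives (i). If the section belongs to $C$, at least $e$ of these zeros are at $P_0$, which gives (ii).
\end{proof}

\subsection{A signed matrix with a degenerate top eigenvalue}

\begin{proof}[Proof of Theorem~\ref{thm:signed}]
Fix a rational $\eta\in(0,\eps/3]$. Take $p$ and $b$ from Lemma~\ref{lem:code}, and set
\begin{equation}\label{eq:constants}
Q=p^2,\qquad\kappa=\frac\eta{4b},\qquad W=\left\lceil\frac{11b^2}\eta\right\rceil .
\end{equation}
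Let $M$ be large and even, and let $C\subset C'$ and $\xi_{ij}$ be as in Lemma~\ref{lem:code}.

Take $Z_9$ on $\set{1,\dots,M}$ from Lemma~\ref{lem:friedman}, and put $K=9I+Z_9$. Then $K\ge0$, and
\begin{equation}
L=W(18I-K)\qtx{satisfies}L\one=0\qtx{and}L\ge\gamma:=3W\ \text{ on }\one^\perp .
\end{equation}
By \eqref{eq:constants},
\begin{equation}\label{eq:gamma}
2b\le\frac\gamma2\qtx{and}\frac2\gamma\le\frac\eta{16b^2}\le\kappa .
\end{equation}

Let $X$ be the space of linear forms on $C'$, and let $C^\perp\subset X$ be the line of forms that vanish on $C$. We work on $\ell^2(\Omega)$ with $\Omega=X\times\set{1,\dots,M}$, and we let $K$ act on the second variable. Define
\begin{align}
(YF)(x,i)&=\frac1Q\sum_{j=1}^b\sum_{a\in\F_Q}F(x+a\xi_{ij},i),\\
(\Pi F)(x,i)&=\frac1Q\sum_{z\in C^\perp}F(x+z,i),
\end{align}
and
\begin{equation}
B_0=WK+Y-\kappa Y^2,\qquad U_0=WK+Y+\kappa Y^2 .
\end{equation}
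The matrices $K$, $Y$ and $\Pi$ are symmetric and have nonnegative entries. Hence $\abs{B_0}\le U_0$ entrywise. Every row of $U_0$ sums to $\rho=18W+b+\kappa b^2$.

The characters of the additive group $X$ are
\begin{equation}
e_f(x)=\exp\pa{\tfrac{2\pi\mathrm i}p\Tr_{\F_Q/\F_p}x(f)},\qquad f\in C'.
\end{equation}
Thus $\ell^2(\Omega)$ is the orthogonal sum of the spaces $\mathcal H_f=e_f\otimes\ell^2(\set{1,\dots,M})$, and these are invariant under all the operators above. On $\mathcal H_f$ the operator $Y$ is multiplication by $y(f)$. The operator $\Pi$ is the identity on $\mathcal H_f$ if $f\in C$, and is zero there otherwise. In particular, $\Pi$ commutes with $B_0$ and $U_0$. Since $0\le y_i(f)\le b$ and $\kappa b\le1$, we have $B_0\ge0$ and $U_0\ge0$.

Set
\begin{equation}
\beta=18W+1-\kappa\qtx{and}\beta_1=18W+1-\tfrac\eta2,\qtx{so}\beta_1<\beta .
\end{equation}
We now estimate $B_0$ and $U_0$ on the spaces $\mathcal H_f$, writing $y=y(f)$.

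First let $f\in C'\setminus C$. On $\mathcal H_f$ we have $\beta-B_0=L+V$, where
\begin{equation}
V=(1-y)\pa{1-\kappa(1+y)}=(1-2\kappa)(1-y)+\kappa(1-y)^2 .
\end{equation}
The first expression gives $\abs V\le\abs{1-y}\le b$. The second expression and Lemma~\ref{lem:code}(i) give
\begin{equation}
\av V\ge\kappa\av{(1-y)^2}\ge\kappa\av{V^2}.
\end{equation}
By \eqref{eq:gamma}, Lemma~\ref{lem:lift} applies, so
\begin{equation}\label{eq:B0}
0\le B_0\le\beta\qtx{on $\mathcal H_f$ for all}f\in C'\setminus C .
\end{equation}
If $y_i(f)=1$ for all $i$, then $V=0$, and $e_f\otimes\one$ is an eigenvector of $B_0$ with eigenvalue exactly $\beta$.

Next let $f\in C\setminus\set0$. On $\mathcal H_f$ we have $\beta_1-U_0=L+V$, where now $V=1-\frac\eta2-y-\kappa y^2$. Thus $\abs V\le2b$. Since $\kappa y^2\le\frac\eta4y$, Lemma~\ref{lem:code}(ii) and \eqref{eq:gamma} give
\begin{equation}
\av V\ge1-\tfrac\eta2-\pa{1+\tfrac\eta4}(1-\eta)\ge\tfrac\eta4\ge\tfrac2\gamma\av{V^2}.
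\end{equation}
By Lemma~\ref{lem:lift}, $U_0\le\beta_1$ on $\mathcal H_f$.

On $\mathcal H_0$ we have $U_0=WK+b+\kappa b^2$, which is at most $15W+2b\le\beta_1$ on the functions orthogonal to $\one$. We conclude that
\begin{equation}\label{eq:U0}
0\le U_0\le\beta_1\qtx{on}\operatorname{Ran}\Pi\cap\one^\perp .
\end{equation}

It remains to clear denominators and to amplify the gap between $\beta_1$ and $\beta$. Let $T$ be $Q^2$ times the denominator of $\kappa$. Then $TB_0$ and $TU_0$ are integer matrices, and $T\beta$ and $T\rho$ are integers. Fix an integer $\nu\ge1$ with $Q(\beta_1/\beta)^\nu\le\delta$, and set
\begin{equation}
\begin{aligned}
B&=Q(I-\Pi)(TB_0)^\nu,&\qquad c&=Q(T\beta)^\nu,\\
U&=Q^2\,\Pi\,(TU_0)^\nu,&\qquad D&=Q^2(T\rho)^\nu .
\end{aligned}
\end{equation}
Note that $c$ and $D$ do not depend on $M$.

The matrix $Q\Pi$ has entries $0$ and $1$, with $1$ on the diagonal. Hence $B$ and $U$ are symmetric integer matrices, and $\abs{Q(I-\Pi)}\le Q^2\Pi$ entrywise. This gives (i). Property (ii) follows from \eqref{eq:U0}, since $Q^2(T\beta_1)^\nu\le\delta c$. By \eqref{eq:B0} and Lemma~\ref{lem:code}(iii), we have $0\le B\le c$, and $c$ is an eigenvalue of $B$ of multiplicity at least $p^{(1-5\eta)M-2}$.

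The size of the matrices is $n=\abs\Omega\le Mp^{2M+2}$. Given $n_0$, take the largest even $M$ with $Mp^{2M+2}\le n_0$. Then $p^M=n_0^{1/2-o(1)}$ as $n_0\to\infty$. Since $\frac12(1-5\eta)>\frac12-\eps$, we obtain (iii) for all large $n_0$.
\end{proof}

\section{Equiangular lines}

In this section we prove Theorems~\ref{thm:main}, \ref{thm:upper} and~\ref{thm:graphs}.

Let $A_G$ denote the adjacency matrix of a graph $G$. Given $N$ equiangular lines, choose a unit vector on each of them, and let $G$ be the graph that joins the pairs with inner product $-\alpha$. The Gram matrix of these vectors is $2\alpha(\lambda I-A_G+\frac12J)$. Conversely, every positive semidefinite matrix of this form is a Gram matrix. Thus $N_\alpha(d)\ge N$ if and only if there is a graph $G$ on $N$ vertices such that
\begin{equation}\label{eq:gram}
\lambda I-A_G+\tfrac12J\ \text{ is positive semidefinite and has rank at most }d .
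\end{equation}

We will use the theorem of Estes \cite{Es} (see also \cite{Sa}) that every totally real algebraic integer is an eigenvalue of the adjacency matrix of a finite graph.

\subsection{Graphs with a prescribed second eigenvalue}\label{sec:graphs}
We start by removing loops and multiple edges.

\begin{lemma}\label{lem:blowup}
Let $\bA$ be a symmetric matrix with nonnegative integer entries, indexed by a finite set $\Lambda$. Suppose each row has sum at most $\Delta$ and at most $s$ nonzero entries. There exists $R_0=R_0(\Delta)$ such that for every even $R\ge R_0$ there is a simple graph $G$ on $\Lambda\times\set{1,\dots,R}$ with the following properties.
\begin{enumerate}[{\rm(i)}]
\item The functions of the first variable form an invariant subspace for $A_G$, on which $A_G$ acts as $\bA$.
\item On the orthogonal complement of this subspace, $A_G$ has norm at most $2\sqrt{s\Delta}$.
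\end{enumerate}
The degrees of $G$ are the row sums of $\bA$, and $A_G$ and $\bA$ have the same spectral radius.
\end{lemma}

\begin{proof}
Let the $(x,y)$ block of $A_G$ be the matrix $Z_a$ of Lemma~\ref{lem:friedman}, with $a=\bA_{xy}$. This defines a simple graph, and (i) is clear.

If $F=(F_x)_{x\in\Lambda}$ has sum zero in each block, then $\norm{(A_GF)_x}\le\sum_y2\sqrt{\bA_{xy}}\,\norm{F_y}$. The symmetric matrix with entries $2\sqrt{\bA_{xy}}$ has row sums at most $2\sqrt{s\Delta}$, by the Cauchy--Schwarz inequality. This gives (ii).

The last statement follows from (i), since the spectral radius of a matrix $A$ with nonnegative entries is $\lim_{j\to\infty}\norm{A^j\one}_\infty^{1/j}$.
\end{proof}

\begin{proposition}\label{prop:graphs}
Let $\theta$ be admissible and let $\eps\in(0,\frac12)$. There exist integers $h$ and $t_0$ such that for every integer $t\ge t_0$, setting $\lambda=t\theta$, there are constants $\Delta\ge D_1>\lambda$ and $R_0$ with the following property. For every sufficiently large $n_0$ there is $n\le n_0$ such that, for every even $R\ge R_0$, some graph $G$ on $N=2hnR$ vertices satisfies:
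\begin{enumerate}[{\rm(i)}]
\item All degrees of $G$ lie in $[D_1,\Delta]$.
\item $A_G\le\lambda I+\frac{D_1}NJ$.
\item The space $\ker(A_G-\lambda)\cap\one^\perp$ has dimension at least $n_0^{\frac12-\eps}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S$ be the adjacency matrix of a graph on $h$ vertices that has $\theta$ as an eigenvalue. Let $P$ be the spectral projection of $S$ associated with the set of conjugates of $\theta$. It is the orthogonal projection onto the kernel of $\chi(S)$, where $\chi$ is the minimal polynomial of $\theta$, so it has rational entries.

Fix a positive integer $q$ such that $S_1=qSP$ has integer entries. Let $w$ be twice the largest absolute value of an entry of $S_1$. Then
\begin{equation}\label{eq:w}
wh\ge2\norm{S_1}\ge2q\theta .
\end{equation}
Apply Theorem~\ref{thm:signed} with $\delta=q\theta/(2wh)$, obtaining $c$ and $D$ and, for large $n_0$, the $n\times n$ matrices $B$ and $U$. Note that $c=\norm B\le\norm U=D$. The numbers $h,q,w,c,D$ depend only on $\theta$ and $\eps$.

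Write $t=2qcu+r$ with integers $u$ and $0\le r<2qc$. We take $t$ so large that $u\ge1$ and $2qc\norm S\le\lambda/2$. On $\R^h\otimes\R^n$ define
\begin{equation}
A_{\rm odd}=2u\,S_1\otimes B+r\,S\otimes I,\qquad
A_{\rm even}=2uw\,J\otimes U+r\,S\otimes I .
\end{equation}
By Theorem~\ref{thm:signed}(i), both matrices $A_\pm=\frac12(A_{\rm even}\pm A_{\rm odd})$ have nonnegative integer entries. Let
\begin{equation}
\bA=\begin{pmatrix}A_+&A_-\\A_-&A_+\end{pmatrix}.
\end{equation}
This matrix acts as $A_{\rm even}$ on the vectors $(F,F)$, and as $A_{\rm odd}$ on the vectors $(F,-F)$.

On $\operatorname{Ran}P\otimes\R^n$ we have $A_{\rm odd}=S\otimes(2quB+r)$. Here the eigenvalues of $S$ are conjugates of $\theta$, so they are at most $\theta$. The eigenvalues of $2quB+r$ lie in $[0,t]$, and $t$ has multiplicity at least $n_0^{1/2-\eps}$. On $\ker P\otimes\R^n$ we have $A_{\rm odd}=rS\otimes I\le\lambda$. Therefore $A_{\rm odd}\le\lambda$, and $\lambda$ is an eigenvalue of $A_{\rm odd}$ of multiplicity at least $n_0^{1/2-\eps}$. The corresponding eigenvectors $(F,-F)$ of $\bA$ are orthogonal to $\one$.

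The matrix $2uw\,J\otimes U$ has the eigenvector $\one$, with eigenvalue
\begin{equation}
D_1:=2uwhD\ge4uqc\,\theta>t\theta=\lambda ,
\end{equation}
where we used \eqref{eq:w}. By Theorem~\ref{thm:signed}(ii), on $\one^\perp$ this matrix is at most $2uwh\delta c=uqc\,\theta\le\lambda/2$. Since also $rS\otimes I\le\lambda/2$, we get $A_{\rm even}\le\lambda I+\frac{D_1}{hn}J$. Combining the two cases,
\begin{equation}\label{eq:bA}
\bA\le\lambda I+\frac{D_1}{2hn}J .
\end{equation}

The row sums of $\bA$ are those of $A_{\rm even}$, so they lie in $[D_1,\Delta]$ with $\Delta=D_1+2qch$. Each row of $\bA$ has at most $s=2h(D+1)$ nonzero entries. As $t\to\infty$, the number $s$ stays fixed and $\Delta=O(t)$. Hence we can choose $t_0$, depending only on $\theta$ and $\eps$, so that $2\sqrt{s\Delta}\le\lambda$ for $t\ge t_0$. The graph $G$ given by Lemma~\ref{lem:blowup} then satisfies (i) and (iii), and (ii) follows from \eqref{eq:bA}.
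\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Apply Proposition~\ref{prop:graphs} with $\eps/2$ in place of $\eps$, fix an even $R\ge R_0$, and let $n_0\to\infty$. By (ii), at most one eigenvalue of $A_G$ exceeds $\lambda$. By (i), every component of $G$ has spectral radius at least $D_1>\lambda$. Thus $G$ is connected, and by (iii) its second largest eigenvalue is $\lambda$. The multiplicity is at least $n_0^{(1-\eps)/2}$, while $N\le2hRn_0$. For large $n_0$ the multiplicity is therefore at least $N^{1/2-\eps}$.
\end{proof}

\subsection{The lower bound}\label{sec:lower}

\begin{proof}[Proof of the lower bound in \eqref{eq:main}]
We apply Proposition~\ref{prop:graphs} with $\eps/2$ in place of $\eps$, and fix $t\ge t_0$. Let $R_1$ be an even integer with $R_1\ge\max\set{R_0,4D_1/\lambda}$. Given a large $d$, set
\begin{equation}
n_0=\left\lfloor\frac d{2hR_1}\right\rfloor\qtx{and}m=\left\lceil n_0^{\frac{1-\eps}2}\right\rceil,
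\end{equation}
and let $n\le n_0$ be given by the proposition.

Let $R$ be the largest even integer with $2hnR\le d+m$, so that $R\ge R_1$. Let $G_1$ be the corresponding graph, on $N_1=2hnR$ vertices. We obtain a graph $G$ on $d+m$ vertices by adding $N_2=d+m-N_1$ isolated vertices to $G_1$. Since $N_2<4hn$, we have
\begin{equation}\label{eq:N2}
\frac{N_2}{N_1}\le\frac2R\le\frac\lambda{2D_1}.
\end{equation}
In particular $N_1\ge d/2$, so $N_1\ge4D_1$ for large $d$.

Write a real vector on $G$ as $F=(F_1,F_2)$, with $F_1$ supported on $G_1$ and $F_2$ on the isolated vertices. Let $s_1$ and $s_2$ be the sums of the entries of $F_1$ and $F_2$. Then
\begin{equation}
s_1^2\le2(s_1+s_2)^2+2N_2\norm{F_2}^2 .
\end{equation}
Using Proposition~\ref{prop:graphs}(ii) and \eqref{eq:N2}, we get
\begin{align}\notag
F^{\mathsf T}\pa{\lambda I-A_G+\tfrac12J}F&\ge-\frac{D_1}{N_1}s_1^2+\lambda\norm{F_2}^2+\tfrac12(s_1+s_2)^2\\
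&\ge\pa{\frac12-\frac{2D_1}{N_1}}(s_1+s_2)^2+\pa{\lambda-\frac{2D_1N_2}{N_1}}\norm{F_2}^2\ge0 .
\end{align}
By Proposition~\ref{prop:graphs}(iii), the kernel of $\lambda I-A_G+\frac12J$ has dimension at least $m$, so its rank is at most $d$. Thus \eqref{eq:gram} holds, and $N_\alpha(d)\ge d+m\ge d+d^{1/2-\eps}$ for all large $d$.
\end{proof}

\subsection{The upper bound}\label{sec:upper}
We use the switching theorem \cite[Theorem~2.1]{JTYZZ}, which rests on \cite{BDKS}. It states that there is $\Delta=\Delta(\alpha)$ such that, for any family of equiangular lines with angle $\arccos\alpha$, the unit vectors can be chosen so that the associated graph has maximum degree at most $\Delta$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume $\Delta>\mu$. Let $N=N_\alpha(d)$, and let $G$ be a graph on $N$ vertices, of maximum degree at most $\Delta$, that satisfies \eqref{eq:gram}. Since $J$ has rank one, at most one eigenvalue of $A_G$ exceeds $\lambda$, and the multiplicity $m$ of $\lambda$ is at least $N-d-1$.

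The characteristic polynomial of $A_G$ has integer coefficients, so $-\mu$ also has multiplicity $m$. For every odd $j$ we thus have
\begin{equation}
0\le\tr A_G^j\le\Delta^j+N\lambda^j-m\mu^j .
\end{equation}
For large $N$, let $j$ be the largest odd integer with $(\Delta/\lambda)^j\le N$. Then
\begin{equation}
m\le2N\pa{\frac\lambda\mu}^j\le2\pa{\frac\mu\lambda}^2N^{1-\tau},\qtx{where}\tau=\frac{\log(\mu/\lambda)}{\log(\Delta/\lambda)}\in(0,1).
\end{equation}
Hence $N-d=O(N^{1-\tau})$. This implies $N=O(d)$, and then $N-d=O(d^{1-\tau})$.
\end{proof}

After decreasing $\tau$, this gives the upper bound in \eqref{eq:main} and completes the proof of Theorem~\ref{thm:main}(ii).

\subsection{Multiples that are spectral radii}\label{sec:linear}
The device of making a matrix positive by a rational rotation also appears in the work of Pankau \cite{Pa} on stretch factors. Here we need to control the denominators as well. For a prime $p$, let $\Z_{(p)}$ denote the ring of rational numbers with denominator prime to $p$.

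\begin{lemma}\label{lem:positive}
Let $\theta>0$ be a totally real algebraic integer with all its conjugates in $[-\theta,\theta]$. For every prime $p$ there is a square matrix $H$ with strictly positive entries in $\Z_{(p)}$ and $\norm H=\theta$.
\end{lemma}

\begin{proof}
The conjugates of $\theta^2$ can be written as $\theta_1^2,\dots,\theta_l^2$, with $\theta=\theta_1>\theta_2>\dots>\theta_l>0$.

Let $S$ be a symmetric $h\times h$ integer matrix with eigenvalue $\theta$. Choose an eigenvector of $S^2$ with eigenvalue $\theta^2$ and with entries in $\Q(\theta^2)$. Let $P$ be the orthogonal projection onto the span of its $l$ Galois conjugates. This span is defined over $\Q$, so $P$ has rational entries, and $P$ commutes with $S^2$. The singular values of $SP$ are $\theta_1,\dots,\theta_l$, together with $h-l$ zeros.

Consider the real matrix
\begin{equation}
H_0=\frac\theta{h+1}\,J\otimes\bigotimes_{i=2}^l\frac1{2\theta}\begin{pmatrix}\theta+\theta_i&\theta-\theta_i\\\theta-\theta_i&\theta+\theta_i\end{pmatrix},
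\end{equation}
where $J$ has size $h+1$. Its entries are strictly positive. Its largest singular value is $\theta$, and is simple. Its singular values include $\theta_1,\dots,\theta_l$ and at least $h$ zeros. By the singular value decomposition,
\begin{equation}\label{eq:svd}
H_0=O_1\pa{SP\oplus E}O_2
\end{equation}
with $O_1,O_2$ orthogonal and $E$ diagonal.

We approximate each ingredient of \eqref{eq:svd} by a matrix over $\Z_{(p)}$.
\begin{enumerate}[(1)]
\item Choose $\nu$ so that $p^\nu P$ has entries in $\Z_{(p)}$. The set $1+p^\nu\Z_{(p)}$ is dense in $\R$, so it contains numbers $a$ arbitrarily close to $0$. For such $a$, the matrix $S(P+a(I-P))$ has entries in $\Z_{(p)}$ and is close to $SP$. It still has $\theta$ as a singular value, because $P$ commutes with $S^2$.
\item We replace $E$ by a nearby diagonal matrix over $\Z_{(p)}$.
\item If $\Xi$ is antisymmetric with entries in $p\Z_{(p)}$, then $(I-\Xi)(I+\Xi)^{-1}$ is orthogonal and has entries in $\Z_{(p)}$. These matrices are dense in the special orthogonal group. Changing the sign of one row if needed, we can approximate $O_1$ and $O_2$ by orthogonal matrices over $\Z_{(p)}$.
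\end{enumerate}
We obtain a matrix $H$ over $\Z_{(p)}$, arbitrarily close to $H_0$, that has $\theta$ as a singular value. If it is close enough, its entries are strictly positive and its second singular value is less than $\theta$. Hence $\norm H=\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(i)}]
Let $\mathcal T$ be the set of positive integers $t$ such that $t\theta$ is the spectral radius of a symmetric matrix with nonnegative integer entries. By Lemma~\ref{lem:blowup}, $k(t\theta)<\infty$ for all $t\in\mathcal T$. The set $\mathcal T$ is closed under addition, because the spectral radius of $A\otimes I+I\otimes A'$ is the sum of those of $A$ and $A'$ for such matrices.

Given a prime $p$, take $H$ from Lemma~\ref{lem:positive}, and let $t$ be the least common denominator of its entries. Then $t$ is prime to $p$, and the matrix
\begin{equation}
\begin{pmatrix}0&tH\\tH^{\mathsf T}&0\end{pmatrix}
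\end{equation}
shows that $t\in\mathcal T$. Thus $\mathcal T$ is an additive semigroup whose elements have greatest common divisor $1$, so it contains all sufficiently large integers.
\end{proof}

\end{document}
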